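\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{main:support}{Theorem~\ref{thrm:support}}
\newtheorem*{main:simple}{Theorem~\ref{thrm:simple}}
\newtheorem*{main:infty}{Theorem~\ref{thrm:infty}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Small supports and topological applications]{Small supports in groups of homeomorphisms, and topological applications}
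\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group of homeomorphisms of a Hausdorff space, of type $\F_n$. We prove that a character of $G$ lies in the Bieri--Neumann--Strebel--Renz invariant $\Sigma^n(G)$ as soon as there are $n+1$ points such that the character is non-zero on the rigid stabilizer of every neighborhood of each of them. We also prove that $G$ is $(n-1)$-connected at infinity as soon as there are $n+1$ points whose neighborhoods all have rigid stabilizers that are not locally finite. Both bounds are sharp. It follows that in a large class of Thompson-like groups the simple commutator subgroup has exactly the same properties $\F_n$ as the ambient group, however large the abelianization is. The class contains all R\"over--Nekrashevych groups of finitely generated self-similar groups, and all finitely generated topological full groups of minimal purely infinite groupoids. The main tool is a version, in every dimension, of the commuting graph criterion for $\Sigma^1$.
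\end{abstract}

\maketitle

\section*{Introduction}

Thompson's group $F$ and the Lodha--Moore groups \cite{LM16} are of type $\F_\infty$ \cite{BG84,Lod20}, and they share two further topological features. One is that their homotopy groups at infinity vanish \cite{BG84,Zar16}. This is one of the four parts of Geoghegan's conjecture about $F$, whose last open part, non-amenability, was settled this year \cite{OAI26,KL26}. The other is that their Bieri--Neumann--Strebel--Renz (BNSR) invariants $\Sigma^n$ omit only an arc of the character sphere \cite{BGK10,LZ23}.

For the Lodha--Moore groups, Zaremsky \cite{Zar16} approached both features through ascending HNN decompositions. These gave the vanishing at infinity. They also reduced the computation of the $\Sigma^n$ to the conjecture that the kernel of one character, $\psi$, is of type $\F_\infty$. Lodha and Zaremsky \cite{LZ23} later proved the conjecture, using Morse theory on a complex made for these groups.

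We show here that the vanishing at infinity and the conjecture are both instances of general theorems, which need no decomposition and no special complex. Let $G$ be any group of homeomorphisms of a Hausdorff space $\Omega$. For $U\subseteq\Omega$ open, the \emph{rigid stabilizer} $G_U$ consists of the elements fixing $\Omega\setminus U$ pointwise. Define the \emph{support} of a character $\chi\colon G\to\R$ to be
\[
\supp\chi=\{x\in\Omega\mid \chi(G_U)\ne0\text{ for every open }U\ni x\}.
\]

\begin{main:support}
If $G$ is of type $\F_n$ and $\supp\chi$ has at least $n+1$ points, then $[\chi]\in\Sigma^n(G)$.
\end{main:support}

Nothing is assumed about the finiteness properties of the $G_U$, or about the dynamics. The support of $\psi$ is the whole Cantor set, so the conjecture of \cite{Zar16} is a special case.

The main application is to simple groups. The usual way to obtain a finitely presented simple group is to prove that some Thompson-like group $G$ is finitely presented and that $[G,G]$ is simple. Since the commutator subgroup may have infinite index, one then has to prove that it is finitely presented as well. This last step has been a recurring obstacle. Matui left it open for the full groups of shifts of finite type \cite[after Corollary~6.25]{Mat15}. For R\"over--Nekrashevych groups, \cite{SWZ19} and \cite{Zar25} avoid it by arranging for the abelianization to be finite. We prove that the step is automatic. Call $G$ \emph{compressible} if $|\Omega|\ge3$ and every proper closed set can be moved into every non-empty open set. Call an element \emph{small} if it fixes a non-empty open set pointwise.

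\begin{main:simple}
Let $G$ be finitely generated, compressible, and generated by small elements. Then $[G,G]$ is simple, and for every $n\in\N\cup\{\infty\}$ it is of type $\F_n$ if and only if $G$ is. The same equivalence holds for every non-trivial normal subgroup of $G$.
\end{main:simple}

The simplicity is classical, and the equivalence is the new part. There is also a version for measure-preserving actions. Together they show that the commutator subgroup of the topological full group of a minimal groupoid inherits type $\F_n$ whenever the groupoid is purely infinite or almost finite (Corollary~\ref{cor:full}).

For homotopy at infinity, call $x\in\Omega$ \emph{active} if $G_U$ fails to be locally finite for every open $U\ni x$.

\begin{main:infty}
If $G$ is of type $\F_n$ and there are at least $n+1$ active points, then $G$ is $(n-1)$-connected at infinity.
\end{main:infty}

Thus a group of type $\F_\infty$ with infinitely many active points has trivial homotopy groups at infinity. In both Theorem~\ref{thrm:support} and Theorem~\ref{thrm:infty}, the number $n+1$ is best possible for every $n$ (Remark~\ref{rmk:sharp}).

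The proofs rest on one construction. We take an arbitrary free cocompact $G$-complex, and label its vertices by subgroups in such a way that adjacent labels commute. The whole complex can then be pushed in the directions of the labels, either upward with respect to a character or away from a finite set. This is a combinatorial relative of the local torus actions of Cheeger and Gromov \cite{CG86}.

The closest earlier work is the following. For $n=1$ our pushing argument amounts to the commuting graph criterion of Koban, McCammond and Meier \cite[Lemma~1.9]{KMM15}. The absence of a higher analogue is noted in \cite[Section~4.1]{Zar16}, and Theorem~\ref{thrm:criterion} supplies one. Commuting subgroups were used to compute higher invariants of right-angled Artin groups in \cite{MMV98}. Sauer and Thumann \cite{ST14}, and Thumann \cite{Thu16}, used products of rigid stabilizers to prove that $H^*(G;\Z G)=0$ for certain local similarity groups and operad groups of type $\mathrm{FP}_\infty$. A related principle for $\ell^2$-cohomology is in \cite{BFS14}.

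\medskip

Section~\ref{sec:groups} collects what we need about groups of homeomorphisms, and Section~\ref{sec:push} sets up labelings and pushing. We treat homotopy at infinity in Section~\ref{sec:infty} and the BNSR-invariants in Section~\ref{sec:bnsr}. Section~\ref{sec:apps} contains the applications.

\section{The groups}\label{sec:groups}

Throughout, $G$ is a group of homeomorphisms of a Hausdorff space $\Omega$, acting on the left. We have $gG_Ug^{-1}=G_{gU}$, so the support of a character and the set of active points are $G$-invariant. If $U_0,\dots,U_k$ are pairwise disjoint, then the $G_{U_i}$ commute and the multiplication map $\prod_i G_{U_i}\to G$ is injective.

\subsection{Local generation}

We say that $G$ is \emph{locally generated} if, for every open cover $\mathcal U$ of $\Omega$, the conjugates of the subgroups $G_U$ with $U\in\mathcal U$ generate $G$.

\begin{observation}\label{obs:nonempty}
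If $G$ is locally generated, then every non-zero character has non-empty support.
\end{observation}

\begin{proof}
If $\supp\chi=\emptyset$, the open sets $U$ with $\chi(G_U)=0$ cover $\Omega$.
\end{proof}

Suppose $G$ is compressible. Then all orbits are dense. There are no isolated points, since a set of two points cannot be moved into a singleton. Hence all orbits are infinite. Also, every small element has a conjugate in $G_U$, for any non-empty open $U$. In particular:

\begin{observation}\label{obs:compress}
If $G$ is compressible and generated by small elements, then the conjugates of $G_U$ generate $G$ for every non-empty open $U$. Hence $G$ is locally generated. \qed
\end{observation}

Now let $\Omega$ be a Cantor set. The group $G$ is \emph{full} if it contains every homeomorphism that locally agrees with elements of $G$. In that case, if $A$ is clopen and $A\cap gA=\emptyset$, then $G$ contains the \emph{swap} $\tau(g,A)$. This element equals $g$ on $A$, equals $g^{-1}$ on $gA$, and is the identity elsewhere.

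We say that $G$ has \emph{comparison} if the following holds. Whenever $A\ne\Omega$ and $B\ne\emptyset$ are clopen sets with $\nu(A)<\nu(B)$ for every $G$-invariant Borel probability measure $\nu$, some $g\in G$ has $gA\subseteq B$. When there are no invariant measures, this is compressibility.

\begin{lemma}\label{lem:full}
Let $G$ be a full group of homeomorphisms of a Cantor set.
\begin{itemize}
\item[(i)] If $G$ is compressible, then it is generated by small elements, and $G_U$ contains an element of infinite order for every non-empty open $U$.
\item[(ii)] If $G$ is minimal and has comparison, then it is locally generated.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Given $g\ne1$, choose a non-empty clopen $A$ with $A\cap gA=\emptyset$ and $A\cup gA\ne\Omega$. Put $\tau=\tau(g,A)$. Then $\tau$ and $\tau g$ are small, and their product is $g$.

For the second claim, take disjoint non-empty clopen sets $A,B\subseteq U$, and $g,h\in G$ with $gA\subsetneq B$ and $hB\subseteq A$. The element $\tau(h,B)\tau(g,A)$ of $G_U$ maps $A$ properly into itself, so it has infinite order.

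(ii) By (i) and Observation~\ref{obs:compress}, we may assume that an invariant measure exists. Let $R$ be a non-empty clopen set. We show that the normal closure $N$ of $G_R$ is $G$.

Finitely many translates of $R$ cover $\Omega$, so there is $\delta>0$ with $\nu(R)\ge\delta$ for all invariant $\nu$. Orbits are infinite, so every point has a clopen neighborhood with more than $2/\delta$ pairwise disjoint translates. We can therefore partition $\Omega\setminus R$ into clopen sets $V_1,\dots,V_r$, with $\nu(V_i)<\delta/2$ for all $i$ and $\nu$.

Suppose $g\in G$ fixes $V_1\cup\dots\cup V_{i-1}$ pointwise. Since $\nu(R\setminus gV_i)>\nu(V_i)$ for all $\nu$, there is $h\in G$ with $hV_i\subseteq R\setminus gV_i$. Put $s=\tau(h,V_i)$ and $t=\tau(hg^{-1},gV_i)$. Then $stg$ fixes $V_1\cup\dots\cup V_i$ pointwise. Each of $s$ and $t$ is supported on a clopen set of measure less than $\delta$ for every $\nu$, so by comparison it has a conjugate in $G_R$. Induction on $i$ gives $G=NG_R=N$.
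\end{proof}

\subsection{Simplicity}

The next result is a form of the argument of Higman \cite{Hig54} and Epstein \cite{Eps70}. We include the proof for completeness. Write $G'=[G,G]$ and $[a,b]=aba^{-1}b^{-1}$.

\begin{proposition}\label{prop:simple}
Let $G$ be finitely generated, compressible, and generated by small elements. Then every non-trivial subgroup of $G$ normalized by $G'$ contains $G'$. In particular, $G'$ is simple.
\end{proposition}

\begin{proof}
First, $G'$ is compressible, and so is non-trivial. Indeed, let $C$ be a proper closed set, and write $g\in G$ as a product $s_1\cdots s_m$ of small elements. Choose conjugates $t_i\in G_{\Omega\setminus C}$ of the $s_i$. Then $g(t_1\cdots t_m)^{-1}$ lies in $G'$ and agrees with $g$ on $C$.

Next, let $K$ be generated by the groups $[G_V,G_V]$ with $V$ open and not dense. It is normal in $G$, and we claim that $K=G'$. Fix finitely many small generators $s_i$. Since $\Omega$ is Hausdorff without isolated points, there is a non-empty open $W$ such that, for each $i$, the union of $W$ with the set of points moved by $s_i$ is not dense. So $G_W$ is central modulo $K$. By Observation~\ref{obs:compress}, $G/K$ is abelian, which proves the claim.

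Now let $N\neq1$ be normalized by $G'$. Choose $k\in N$ and a non-empty open $U$ with $kU\cap U=\emptyset$. For $a,b\in G'\cap G_U$ we have $[a,b]=[[a,k],b]\in N$.

Finally, let $a,b\in G_V$ with $V$ open and not dense. Choose pairwise disjoint non-empty open sets $W_1,W_2,W_3$ missing $V$. Take a conjugate $a_1\in G_{W_1}$ of $a$ and a conjugate $b_2\in G_{W_2}$ of $b$. The elements $aa_1^{-1}$ and $bb_2^{-1}$ lie in $G'$, fix $W_3$ pointwise, and have commutator $[a,b]$. Some element of $G'$ conjugates both into $G_U$, so $[a,b]\in N$. Hence $K\le N$.
\end{proof}

\section{Labelings and pushing}\label{sec:push}

\subsection{Models}

Fix $n\in\N$. An \emph{$n$-model} for $G$ is an $(n-1)$-connected simplicial complex $X$ of dimension at most $n$, with a free cocompact simplicial action of $G$. A group has an $n$-model if and only if it is of type $\F_n$; see \cite[Chapter~7]{Geo08}. Subdivisions of $n$-models are $n$-models.

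We give $X^{(0)}$ the edge-path metric $d$. For $A\subseteq X^{(0)}$, write $N_r(A)$ for its closed $r$-neighborhood and $X[A]$ for the full subcomplex on $A$. The barycentric coordinates of a point $x\in X$ are denoted $t_v(x)$. The \emph{carrier} of $x$ is the smallest simplex containing it.

\begin{observation}\label{obs:uniform}
For every $r$ there is $r'$ such that, for all vertices $v$ and all $k<n$, every map $S^k\to X[N_r(v)]$ is null-homotopic in $X[N_{r'}(v)]$.
\end{observation}

\begin{proof}
The inclusion into $X$ of the $(n-1)$-skeleton of the finite complex $X[N_r(v)]$ is null-homotopic, and a null-homotopy has compact image. There are finitely many orbits of vertices.
\end{proof}

\subsection{Labelings}

\begin{definition}
A \emph{labeling} of an $n$-model $X$ assigns a finite set $S_v\subseteq G$ to each vertex $v$, so that:
\begin{itemize}
\item[(L1)] $S_{gv}=gS_vg^{-1}$ for all $g$ in some finite-index subgroup $G_0\le G$, and
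\item[(L2)] the elements of $S_v$ commute with those of $S_w$ whenever $v$ and $w$ are adjacent.
\end{itemize}
We write $H_v=\langle S_v\rangle$.
\end{definition}

The following lemma is our source of labelings. Its point is that $X$ has only finitely many orbits of edges, so we can choose points of $\Omega$ first and small neighborhoods afterward.

\begin{lemma}\label{lem:color}
Let $G$ be of type $\F_n$, and let $P\subseteq\Omega$ be a $G$-invariant set with at least $n+1$ points. Then there are an $n$-model $X$, a finite-index subgroup $G_0\le G$, and open sets $U_v\subseteq\Omega$ for $v\in X^{(0)}$, with the following properties. Each $U_v$ meets $P$, we have $U_{gv}=gU_v$ for $g\in G_0$, and $U_v\cap U_w=\emptyset$ whenever $v$ and $w$ are adjacent.
\end{lemma}

\begin{proof}
Let $X$ be the barycentric subdivision of an $n$-model. Each vertex has a type in $\{0,\dots,n\}$, namely the dimension of the simplex of which it is the barycenter. Types are $G$-invariant, and adjacent vertices have different types. We first construct a $G_0$-equivariant map $v\mapsto x_v$ from $X^{(0)}$ to $P$ that takes different values at adjacent vertices.

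If $P$ is finite, let $G_0$ be its pointwise stabilizer. Choose distinct $p_0,\dots,p_n\in P$, and put $x_v=p_i$ when $v$ has type $i$.

If $P$ is infinite, let $G_0=G$ and treat the orbits of vertices one at a time. A representative $v$ has finitely many neighbors, none of them in its own orbit. Choose $x_v\in P$ different from the points already assigned to these neighbors, and extend equivariantly.

Now take a representative $\{v,w\}$ of each $G_0$-orbit of edges, and choose disjoint open sets $O_{v,w}\ni x_v$ and $O_{w,v}\ni x_w$. The action on edges is free, so this choice extends equivariantly to all edges. Let $U_v$ be the intersection of the finitely many sets $O_{v,w}$.
\end{proof}

Given these sets, choose a finite set $S_v\subseteq G_{U_v}$ for one vertex $v$ in each $G_0$-orbit, and extend by (L1). Whatever the choices, the result is a labeling.

\subsection{The pushing complex}

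Fix a labeling of $X$. Let $\Gamma_v$ be the simplicial Cayley graph of $H_v$, with edges $\{a,as\}$ for $s\in S_v\setminus\{1\}$, based at $1$. For a simplex $\sigma$ of $X$, put $Y_\sigma=\prod_{v\in\sigma}\Gamma_v$. We regard $Y_\sigma$ as a subset of $\prod_{v\in X^{(0)}}\Gamma_v$ by setting the other coordinates equal to $1$. The \emph{pushing complex} is the CW-complex
\[
Z=\bigcup_\sigma\ \sigma\times Y_\sigma .
\]
Its cells are the products of a face of some $\sigma$ with a cube of $Y_\sigma$. It contains $X=X\times\{1\}$ as a subcomplex.

A vertex of $\sigma\times Y_\sigma$ is a pair $(w,a)$, where $w$ is a vertex of $\sigma$ and $a=(a_v)\in\prod_{v\in\sigma}H_v$. By (L2) the $a_v$ commute, so we can define $\mu\colon Z^{(0)}\to X^{(0)}$ by
\[
\mu(w,a)=\Big(\prod_v a_v\Big)w .
\]

\begin{lemma}[Transfer]\label{lem:transfer}
There is a constant $c$ with the following properties.
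\begin{itemize}
\item[(i)] If $z$ and $z'$ are vertices of a common cell of $Z$, then $d(\mu(z),\mu(z'))\le c$.
\item[(ii)] Let $Z'\subseteq Z$ be a subcomplex and let $k<n$. If a map $f\colon S^k\to X\cap Z'$ is null-homotopic in $Z'$, then it is null-homotopic in $X[N_c(\mu(Z'^{(0)}))]$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a cell of $\sigma\times Y_\sigma$. There are $a_v\in H_v$ such that all its vertices have the form $(w,(a_vs_v))$, with $w\in\sigma$ and $s_v\in S_v\cup\{1\}$. By (L2),
\[
\mu(w,(a_vs_v))=\Big(\prod_v a_v\Big)\Big(\prod_v s_v\Big)w .
\]
So the $\mu$-images of these vertices lie in a translate of the finite set
\[
A_\sigma=\Big\{\Big(\prod_{v\in\sigma} s_v\Big)w\ \Big|\ w\in\sigma,\ s_v\in S_v\cup\{1\}\Big\}.
\]
By (L1) we have $A_{g\sigma}=gA_\sigma$ for $g\in G_0$. As there are finitely many $G_0$-orbits of simplices, the diameters of the $A_\sigma$ have a common bound $c_0$. This proves (i).

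For (ii), we extend $\mu$ to a map $\Phi\colon Z^{(n)}\to X$ that is the identity on $X$. We do so one skeleton at a time, finding constants $r_j$ such that $\Phi(e)\subseteq X[N_{r_j}(\mu(z))]$ for every closed cell $e$ of dimension at most $j$ and every vertex $z$ of $e$. Start with $r_0=0$.

Let $e$ be a $j$-cell not in $X$, with $1\le j\le n$, and let $z$ be a vertex of $e$. Then $\Phi$ maps the sphere $\partial e$ into $X[N_r(\mu(z))]$, where $r=r_{j-1}+c_0$. Observation~\ref{obs:uniform} extends $\Phi$ over $e$ inside $X[N_{r'}(\mu(z))]$, where we may assume $r'\ge r$. So $r_j=r'+c_0+1$ works, also for the cells of $X$. Put $c=r_n$.

Now let $f$ be as in (ii). It maps into $Z'^{(n)}$, and $k+1\le n$, so by cellular approximation it is null-homotopic in $Z'^{(n)}$. Compose a null-homotopy with $\Phi$.
\end{proof}

\section{Vanishing homotopy at infinity}\label{sec:infty}

An infinite group $G$ with an $n$-model $X$ is \emph{$(n-1)$-connected at infinity} if for every finite $K\subseteq X^{(0)}$ there is a finite $D\subseteq X^{(0)}$ such that, for $k<n$, every map $S^k\to X[X^{(0)}\setminus D]$ is null-homotopic in $X[X^{(0)}\setminus K]$. This does not depend on the model; see \cite[Chapter~17]{Geo08}.

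\begin{proposition}\label{prop:infty}
Suppose an $n$-model $X$ for $G$ has a labeling in which every $H_v$ is infinite, and the multiplication map $\prod_{v\in\sigma}H_v\to G$ is injective for every simplex $\sigma$. Then $G$ is $(n-1)$-connected at infinity.
\end{proposition}

\begin{proof}
Let $K$ be finite, let $c$ be as in Lemma~\ref{lem:transfer}, and put $K'=N_c(K)$. Let $Z'\subseteq Z$ consist of the cells that have no vertex in $\mu^{-1}(K')$. By Lemma~\ref{lem:transfer}(ii), it suffices to find a finite $D$ such that spheres of dimension less than $n$ in $X[X^{(0)}\setminus D]$ are null-homotopic in $Z'$. We will push all of $X$ into $Z'$ by a bounded homotopy.

For a vertex $v$, let $C_v\subseteq H_v$ be the set of all $v$-coordinates $a_v$ of vertices $(w,a)\in\sigma\times Y_\sigma$ with $\mu(w,a)\in K'$, where $\sigma$ ranges over the simplices containing $v$. The action on $X$ is free and multiplication is injective, so $a$ is determined by $\sigma$, $w$ and $\mu(w,a)$. Hence
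\[
|C_v|\le M:=\Delta(n+1)|K'|,
\]
where $\Delta$ bounds the number of simplices containing a vertex.

The graph $\Gamma_v$ is connected and infinite, so its ball of radius $M$ about $1$ contains a vertex $b_v\notin C_v$. Let $\gamma_v\colon[0,1]\to\Gamma_v$ parametrize a geodesic from $1$ to $b_v$. For $s\in[0,1]$, define $q_s\colon X\to Z$ by
\[
q_s(x)=\bigg(x,\ \Big(\gamma_v\Big(\frac{s\,t_v(x)}{\max_u t_u(x)}\Big)\Big)_v\bigg).
\]
This is a homotopy starting at the inclusion, and it carries each simplex $\sigma$ into $\sigma\times Y_\sigma$.

We claim that $q_1(X)\subseteq Z'$. Let $x$ have carrier $\sigma$, and choose $v\in\sigma$ with $t_v(x)$ maximal. The $v$-coordinate of $q_1(x)$ is the vertex $b_v$. So $q_1(x)$ lies in a cell of $\sigma\times Y_\sigma$ all of whose vertices have $v$-coordinate $b_v$. Since $b_v\notin C_v$, this cell belongs to $Z'$.

Next, for any $s$ and any $x\in\sigma$, the point $q_s(x)$ lies in a cell of $\sigma\times Y_\sigma$ whose vertices $(w,a)$ have each $a_v$ on $\gamma_v$. Such a vertex is joined to $(w,1)$ by at most $(n+1)M$ edges of $Z$. By Lemma~\ref{lem:transfer}(i), $d(\mu(w,a),w)\le c(n+1)M$. Put $D=N_{c(n+1)M}(K')$. Then $q_s$ maps $X[X^{(0)}\setminus D]$ into $Z'$ for every $s$.

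Now let $f\colon S^k\to X[X^{(0)}\setminus D]$ with $k<n$, and extend it to $\bar f\colon B^{k+1}\to X$. In $Z'$, the maps $q_s\circ f$ form a homotopy from $f$ to $q_1\circ f$, and the latter extends to $q_1\circ\bar f$.
\end{proof}

\begin{theorem}\label{thrm:infty}
If $G$ is of type $\F_n$ and there are at least $n+1$ active points, then $G$ is $(n-1)$-connected at infinity.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:color} to the set of active points. No $G_{U_v}$ is locally finite, so we can choose each $S_v\subseteq G_{U_v}$ to generate an infinite group. The sets $U_v$ with $v\in\sigma$ are pairwise disjoint, so multiplication is injective. Proposition~\ref{prop:infty} applies.
\end{proof}

\section{The BNSR-invariants}\label{sec:bnsr}

Let $X$ be an $n$-model for $G$, and let $\chi\colon G\to\R$ be a non-zero character. Choose $\eta\colon X^{(0)}\to\R$ with $\eta(gv)=\chi(g)+\eta(v)$. By cocompactness, $\eta$ is $\lambda$-Lipschitz for some $\lambda$. Write $X_{\ge t}$ for the full subcomplex on the vertices with $\eta\ge t$.

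By definition, $[\chi]\in\Sigma^n(G)$ if for every $t$ there is $t'\le t$ such that, for $k<n$, every map $S^k\to X_{\ge t}$ is null-homotopic in $X_{\ge t'}$. This does not depend on $X$ or $\eta$; see \cite[Section~1]{WZ15}. Our hypotheses are all invariant under $\chi\mapsto-\chi$, so sign conventions will not matter. We use the following theorem of Bieri and Renz.

\begin{cit}\cite[Theorem~1.1]{BGK10}\label{cit:BR}
Suppose $G$ is of type $\F_n$ and $[G,G]\le N\le G$. Then $N$ is of type $\F_n$ if and only if $\Sigma^n(G)$ contains the class of every non-zero character vanishing on $N$.
\end{cit}

\subsection{Tools}

\begin{proposition}\label{prop:up}
Suppose an $n$-model $X$ for $G$ has a labeling $S_v=\{h_v\}$ with $\chi(h_v)>0$ for all $v$. Then $[\chi]\in\Sigma^n(G)$.
\end{proposition}

\begin{proof}
By (L1), $\chi(h_v)$ takes finitely many values. Let $\varepsilon>0$ be the least. Each $h_v$ has infinite order, so we may identify $\Gamma_v$ with $\R$, the vertex $h_v^m$ corresponding to $m$. For $T\ge0$, define $p_T\colon X\to Z$ by
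\[
p_T(x)=\big(x,\,(T\,t_v(x))_v\big).
\]
This depends continuously on $T$, and $p_0$ is the inclusion.

If $x$ has carrier $\sigma$, then $p_T(x)$ lies in the cell
\[
\sigma\times\prod_{v\in\sigma}\big[\lfloor Tt_v(x)\rfloor,\lceil Tt_v(x)\rceil\big].
\]
A vertex $z=(w,(m_v))$ of this cell has all $m_v\ge0$, and $\sum_v m_v\ge T-(n+1)$. Therefore
\begin{equation}\label{eq:height}
\eta(\mu(z))=\eta(w)+\sum_v m_v\chi(h_v)\ \ge\ \eta(w)+\varepsilon\max\{0,\,T-n-1\}.
\end{equation}

Fix $t$, and let $Z'$ consist of the cells of $Z$ all of whose vertices satisfy $\eta\circ\mu\ge t$. Let $f\colon S^k\to X_{\ge t}$ with $k<n$, and extend it to $\bar f\colon B^{k+1}\to X$. By \eqref{eq:height}, $p_T\circ f$ maps into $Z'$ for all $T\ge0$. The image of $\bar f$ lies in a finite subcomplex, so \eqref{eq:height} also shows that $p_T\circ\bar f$ maps into $Z'$ for large $T$. Hence $f$ is null-homotopic in $Z'$. By Lemma~\ref{lem:transfer}(ii), it is null-homotopic in $X_{\ge t-\lambda c}$.
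\end{proof}

The proposition gives a criterion for abstract groups. Let $\mathcal C_\chi$ be the flag complex with vertex set $\{g\in G\mid\chi(g)>0\}$, in which distinct vertices are adjacent when they commute. The group $G$ acts on it by conjugation.

\begin{theorem}[Commuting complexes]\label{thrm:criterion}
Let $G$ be any group of type $\F_n$. If $\mathcal C_\chi$ has a $G$-invariant $(n-1)$-connected subcomplex $L$, then $[\chi]\in\Sigma^n(G)$.
\end{theorem}

\begin{proof}
Let $X$ be an $n$-model. Since the action on $X$ is free and $L$ is $(n-1)$-connected, there is a continuous equivariant map $X\to L$, built one orbit of simplices at a time. By cocompactness we can subdivide $X$ so that the open star of each vertex $v$ maps into the open star of some vertex $h_v$ of $L$. Choose $h_v$ on orbit representatives and extend equivariantly.

The open stars of adjacent vertices $v$ and $w$ meet, so $h_v$ and $h_w$ are equal or adjacent. In either case they commute. Now apply Proposition~\ref{prop:up}.
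\end{proof}

For $n=1$ this recovers the criterion of \cite{KMM15}. There one has a set $J$ of elements with $\chi\ne0$, whose commuting graph is connected, such that each member of a generating set commutes with some element of $J$. After inverting some elements we may assume $\chi>0$ on $J$. Then $sJs^{-1}$ meets $J$ for each generator $s$, so the union of the conjugates of the commuting graph is connected.

\subsection{Characters with large support}

\begin{theorem}\label{thrm:support}
If $G$ is of type $\F_n$ and $\supp\chi$ has at least $n+1$ points, then $[\chi]\in\Sigma^n(G)$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:color} to $P=\supp\chi$. Each $U_v$ meets $P$, so we can choose $h_v\in G_{U_v}$ with $\chi(h_v)>0$. This gives a labeling as in Proposition~\ref{prop:up}.
\end{proof}

\begin{corollary}\label{cor:sphere}
Let $G$ be of type $\F_n$ and locally generated, with no finite orbit in $\Omega$. Then $\Sigma^n(G)$ is the whole character sphere, and every subgroup containing $[G,G]$ is of type $\F_n$.
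\end{corollary}

\begin{proof}
The support of a non-zero character is non-empty by Observation~\ref{obs:nonempty}. It is invariant, and hence infinite. Apply Theorem~\ref{thrm:support} and Citation~\ref{cit:BR}.
\end{proof}

\begin{remark}\label{rmk:sharp}
The bound $n+1$ is sharp in Theorems~\ref{thrm:infty} and~\ref{thrm:support}. Let $Q$ be a non-trivial finitely generated free group. Choose finite-index normal subgroups $Q_1\ge Q_2\ge\cdots$ with trivial intersection. Then $Q$ acts faithfully on the one-point compactification of $\coprod_iQ/Q_i$, and every neighborhood of the added point supports some $Q_i$. The added point is therefore the only active point, and it is the support of every non-zero character. Let $Q^n$ act on the disjoint union of $n$ copies of this space.

For $Q=\Z$ there are exactly $n$ active points, and $\Z^n$ is not $(n-1)$-connected at infinity. For $Q$ of rank two, the character sending all the standard generators to $1$ has $n$ points in its support. Its kernel is the Stallings--Bieri group, which is not of type $\F_n$ \cite{Bie76}. So this character or its negative lies outside $\Sigma^n(Q^n)$.
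\end{remark}

\section{Applications}\label{sec:apps}

\subsection{Simple groups}

\begin{theorem}\label{thrm:simple}
Let $G$ be finitely generated, compressible, and generated by small elements. Then $[G,G]$ is simple, and for every $n\in\N\cup\{\infty\}$ it is of type $\F_n$ if and only if $G$ is. The same equivalence holds for every non-trivial normal subgroup of $G$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:simple}, $[G,G]$ is simple and lies in every non-trivial normal subgroup $N$. It suffices to treat finite $n$. The group $G$ has no finite orbit, and it is locally generated by Observation~\ref{obs:compress}. So if $G$ is of type $\F_n$, then $N$ is too, by Corollary~\ref{cor:sphere}. Conversely, $G/N$ is a finitely generated abelian group, and type $\F_n$ is closed under extensions.
\end{proof}

We now turn to topological full groups. The following facts are due to Matui, and we refer to his papers for the terminology.

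\begin{cit}\label{cit:matui}
Let $\mathcal G$ be a minimal, essentially principal \'etale groupoid whose unit space is a Cantor set, and let $[[\mathcal G]]$ be its topological full group.
\begin{itemize}
\item[(i)] If $\mathcal G$ is purely infinite, then $[[\mathcal G]]$ is compressible \cite[Proposition~4.11]{Mat15}.
\item[(ii)] If $\mathcal G$ is almost finite, then $[[\mathcal G]]$ has comparison \cite[Lemma~6.7]{Mat12} and its commutator subgroup is simple \cite[Theorem~4.7]{Mat15}.
\item[(iii)] If $\mathcal G$ is the groupoid of an irreducible one-sided shift of finite type, or its reduction to a non-empty clopen set, then $\mathcal G$ is purely infinite and $[[\mathcal G]]$ is of type $\F_\infty$ \cite[Lemma~6.1, Theorem~6.21]{Mat15}.
\end{itemize}
\end{cit}

\begin{corollary}\label{cor:full}
Let $G$ be a minimal full group of homeomorphisms of a Cantor set, with comparison. If $G$ is of type $\F_n$, then so is every subgroup containing $[G,G]$. In particular, if $\mathcal G$ is as in Citation~\ref{cit:matui} and is purely infinite or almost finite, and $[[\mathcal G]]$ is of type $\F_n$, then its commutator subgroup is a simple group of type $\F_n$.
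\end{corollary}

\begin{proof}
The first claim follows from Lemma~\ref{lem:full}(ii) and Corollary~\ref{cor:sphere}. For the second, use Citation~\ref{cit:matui}. In the purely infinite case, simplicity follows from Lemma~\ref{lem:full}(i) and Proposition~\ref{prop:simple}.
\end{proof}

With Citation~\ref{cit:matui}(iii), this answers Matui's question. For every such shift, the commutator subgroup and the kernel of the index map are of type $\F_\infty$.

\begin{corollary}\label{cor:RN}
Let $H$ be a self-similar group of automorphisms of the rooted $d$-ary tree, $d\ge2$. If $H$ is of type $\F_n$, with $n\in\N\cup\{\infty\}$, then the commutator subgroup of the R\"over--Nekrashevych group $V_d(H)$ is a simple group of type $\F_n$.
\end{corollary}

\begin{proof}
The group $V_d(H)$ is full. It is compressible because it contains the Higman--Thompson group $V_d$, and it is of type $\F_n$ by \cite[Theorem~4.15]{SWZ19}. Apply Lemma~\ref{lem:full}(i) and Theorem~\ref{thrm:simple}.
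\end{proof}

The simple groups coming from compressible full groups are also highly connected at infinity.

\begin{corollary}
Let $G$ be a full compressible group of homeomorphisms of a Cantor set, of type $\F_n$ with $n\in\N$. Then every non-trivial normal subgroup of $G$ is $(n-1)$-connected at infinity.
\end{corollary}

\begin{proof}
Such a subgroup $N$ contains $[G,G]$ and is of type $\F_n$, by Lemma~\ref{lem:full}(i), Proposition~\ref{prop:simple} and Theorem~\ref{thrm:simple}. Given a non-empty open $U$, choose disjoint non-empty clopen sets $A,B\subseteq U$. There is an element $a\in G_A$ of infinite order, and it has a conjugate $b\in G_B$. Then $ab^{-1}\in N\cap G_U$ has infinite order. So every point is active for $N$, and Theorem~\ref{thrm:infty} applies.
\end{proof}

\subsection{The Lodha--Moore groups}

We finish by returning to the four groups of \cite{Zar16}. They act faithfully on $2^\N$, and they are of type $\F_\infty$; see \cite{Lod20} and \cite[Section~5]{Zar16}. For every finite word $s$ containing both digits, each of the groups contains a generator $y_s$ supported in the cone of $s$. In the basis of characters used in \cite{Zar16}, $\chi(y_s)$ is the $\psi$-coefficient of $\chi$.

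Every non-empty open set contains such a cone. Hence every point is active, and every character with non-zero $\psi$-coefficient has support $2^\N$. Theorem~\ref{thrm:infty} now gives the vanishing at infinity proved in \cite{Zar16}. Theorem~\ref{thrm:support} puts all of these characters in $\Sigma^\infty$. In particular $\ker\psi$ is of type $\F_\infty$, as conjectured in \cite{Zar16} and first proved in \cite{LZ23}.

\begin{remark}
Our theorems take the finiteness properties of $G$ as input. They do not decide whether a character with at most $n$ points in its support lies in $\Sigma^n$. Already for $F$, the characters with support $\{0,1\}$ show both behaviors when $n\ge2$ \cite{BGK10}. We also do not know whether, for a group of type $\F_n$, infinite locally finite rigid stabilizers can replace active points in Theorem~\ref{thrm:infty}. The proof needs a single Cayley graph $\Gamma_v$ with arbitrarily many vertices.
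\end{remark}

\end{document}
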